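\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\Wp}{w^{(p)}}
\newcommand{\Wc}{w^{(c)}}
\newcommand{\Wt}{w^{(t)}}
\newcommand{\ul}{u^{\rm loc}}
\newcommand{\un}{u^{\text{\rm non-loc}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Sharpness of Lions' energy criterion]{Sharpness of Lions' $L^4$ energy criterion for the Navier--Stokes equations in $\R^3$}
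\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Lions and Galdi, every weak solution of the Navier--Stokes equations in $L^4([0,T]\times\R^3)$ satisfies the energy equality. We prove that the exponent $4$ is sharp: for every $r<4$ there is a nonzero, unforced weak solution in $L^r([0,T]\times\R^3)$ that starts from rest. More generally, for every $\sigma>0$, infinitely many weak solutions branch off from any classical solution and belong to $L^2_tH^{1-2\sigma}_x$ and to all $L^p_tL^q_x$ with $q\ge2$ and $\frac1p+\frac1q\ge\frac12+\sigma$. The proof uses the splitting of Miao, Nie and Ye into a compactly supported stress and a non-local perturbation fluid. The new building blocks are planar flows whose lifetime exceeds every power of their Reynolds number.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the energy balance for the unforced Navier--Stokes equations
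\begin{equation}\label{NS}\tag{NS}
\partial_tu-\Delta u+\Div(u\otimes u)+\nabla P=0,\qquad \Div u=0\qquad\text{on }[0,T]\times\R^3 .
\end{equation}
Classical solutions satisfy
\begin{equation}\label{EE}
\|u(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2\dd s=\|u_0\|_{L^2}^2 ,
\end{equation}
whereas the solutions of Leray \cite{Leray} and Hopf \cite{Hopf} in $L^\infty_tL^2\cap L^2_tH^1$ are only known to satisfy the corresponding inequality. Lions \cite{Lions} proved \eqref{EE} for Leray--Hopf solutions in $L^4_{t,x}$. Shinbrot \cite{Shin} extended this to
\begin{equation}\label{LS}
u\in L^p([0,T];L^q(\R^3)),\qquad \tfrac1p+\tfrac1q\le\tfrac12,\quad q\ge4 .
\end{equation}
These conditions are the viscous counterpart of Onsager's threshold, see \cite{CL20}. Lions' criterion is in fact valid in the following much larger class.

\begin{definition}[Weak solution]
Let $u_0\in L^2(\R^3)$ be divergence-free. A divergence-free field $u\in L^2([0,T]\times\R^3)$ is a \emph{weak solution} of \eqref{NS} if, for all divergence-free $\phi\in C_c^\infty([0,T)\times\R^3)$,
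\[
\int_0^T\!\!\int_{\R^3}u\cdot(\partial_t\phi+\Delta\phi)+u\otimes u:\nabla\phi\dd x\dd t=-\int_{\R^3}u_0\cdot\phi(0)\dd x .
\]
\end{definition}

Galdi \cite{Galdi} proved that every weak solution in $L^4([0,T]\times\R^3)$ is a Leray--Hopf solution and satisfies \eqref{EE}. By weak--strong uniqueness \cite{Serrin}, it then agrees with the classical solution as long as the latter exists. Thus no weak solution in $L^4_{t,x}$ can branch off from a classical one, although this space lies well below the Ladyzhenskaya--Prodi--Serrin space $L^5_{t,x}$.

In the opposite direction, Buckmaster and Vicol \cite{BV} constructed periodic weak solutions that violate \eqref{EE} and lie in $C_tH^\beta$ for a small $\beta>0$; see also \cite{BCV}. Cheskidov and Luo \cite{CL22} reached $L^p_tL^\infty$ for all $p<2$, which shows that the endpoint $(2,\infty)$ of \eqref{LS} is sharp. Miao, Nie and Ye \cite{MNY} proved this in $\R^3$. Further mechanisms appear in \cite{CP,CDP,NW,Zhao}. As far as we know, none of these constructions comes close to $L^4_{t,x}$ or to $L^2_tH^1$. Even for the Euler equations, the intermittent schemes of \cite{BMNV,NV} stop at $H^{1/2}$. Non-unique Leray--Hopf solutions have recently been obtained in \cite{HWY,HQSZ}. They obey the energy inequality and start from singular data, so they do not bear on the question whether the exponent $4$ in the Lions--Galdi theorem can be lowered.

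Our main theorem shows that it cannot.

\begin{theorem}[Sharpness of the energy criterion]\label{main}
Let $0<\sigma\le\frac14$ and $0<T_1<T_2<T$, and let $v\in C([0,T];H^3(\R^3))$ solve \eqref{NS}. There are infinitely many weak solutions $u$ such that $u=v$ on $[0,T_1]$, $u$ is bounded and continuous in $L^2$ on $[T_2,T]$, $u(T_2)\ne v(T_2)$, and
\[
u\in L^2([0,T];H^{1-2\sigma}(\R^3))\cap L^p([0,T];L^q(\R^3))
\]
for all $p\in[1,\infty]$ and $q\in[2,\infty]$ with $\frac1p+\frac1q\ge\frac12+\sigma$.

In particular, for every $r\in[2,4)$ and $s<1$ there is a nonzero weak solution in $L^r_{t,x}\cap L^2_tH^s$ with zero initial data.
\end{theorem}

\begin{remark}
The theorem reaches every point of the Lions--Shinbrot line from the flexible side. Since $q=2$ is allowed, it also shows that weak--strong uniqueness fails in $L^p_tL^2\cap L^2_tH^s$ for all $p<\infty$ and $s<1$, that is, arbitrarily close to the Leray--Hopf class. The solutions depend on $\sigma$, and we do not claim that they lie in $L^\infty_tL^2$. Whether all Leray--Hopf solutions satisfy \eqref{EE} is not decided here.
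\end{remark}

We now describe the proof. A vortex tube of unit length, radius $\ell$, velocity $\ell^{-1}$ and lifetime $\ell^2$ has $L^p_tL^q_x$ norm $\ell^{2/p+2/q-1}$. Such tubes are therefore critical for \eqref{LS}. We want to create each tube from thinner ones, while the total length grows only by a small power of the ratio of the radii. However, creating a tube of Reynolds number $A$ costs a power of $A$. This loss can be afforded only if the tube afterwards \emph{expands on its own by a factor larger than every power of $A$}.

We construct planar flows with this property, up to negligible errors. They consist of three concentric regular $n$-gons of viscous vortices, with zero total circulation, and of $n$ small fast dipoles. The dipoles bounce between the polygons and redistribute angular momentum so that all three polygons expand. The Reynolds number is at most $\exp(C\log^2n)$, and the expansion continues until time $\exp(\sqrt n)$. The later decay of the flow need not be understood. Whatever happens, the tube exerts an axial tension equal to its kinetic energy per unit length, and this is the stress we use.

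Such flows may be very unstable, and they are not compactly supported. To deal with both difficulties we use the key idea of Miao, Nie and Ye \cite{MNY}. The velocity is split into a large, compactly supported part $\ul$ and a part $\un$ that is small in a critical norm. All small errors are absorbed by an \emph{incompressible perturbation fluid} $\Wt$, which solves a forced Navier--Stokes system around $\un$ only. The interaction $\ul\otimes\Wt+\Wt\otimes\ul$ is a compactly supported symmetric stress and is passed to the next generation of tubes. In this way the equations are never solved around a large flow.

Several other ingredients have precedents. The disjoint periodic lines are those of Mikado flows \cite{DS}. Viscously decaying flows generate a prescribed larger-scale flow in \cite{CP,CDP}, and dipoles carry stress in \cite{BCK}. The expansion of viscous vortices follows Gallay \cite{Gallay} and Dolce--Gallay \cite{DG}. The scattering of a dipole by a vortex is classical \cite{Aref}. Fast messenger bodies, and polygons with many sides, are used for the $N$-body problem by Xia \cite{Xia} and Gerver \cite{Gerver}.

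\section{Preliminaries}
This section collects the linear estimates, a geometric lemma and the planar building block.

\medskip\noindent\textbf{Notation.}
We write $(a\otimes b)_{ij}=a_ib_j$, $(\Div F)_j=\partial_iF_{ij}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The Leray projector is $\PP$. For $\V>0$ we set
\[
\|f\|_{\V}=\|f\|_{L^\infty}+\V^{-1/2}\|f\|_{L^2}.
\]
The kernel of $e^{t\Delta}\PP\Div$ has $L^1$ norm $Ct^{-1/2}$. Together with the identity $F=e^{\varrho^2\Delta}F-\int_0^{\varrho^2}e^{t\Delta}\Delta F\dd t$, this gives
\begin{equation}\label{oseen}
\|e^{t\Delta}\PP\Div F\|_\V\lesssim t^{-1/2}\|F\|_\V,\qquad
\varrho\|\PP\Div F\|_\V\lesssim\|F\|_\V+\varrho^2\|\nabla^2F\|_\V .
\end{equation}
A \emph{regular solution} is a bounded mild solution of \eqref{NS} in $C_tL^2$. The next lemma is standard, see \cite[Section 4]{KNSS}.

\begin{lemma}\label{regular}
A divergence-free datum $u_0\in L^2\cap L^\infty$ has a unique regular solution for a time $c\|u_0\|_{L^\infty}^{-2}$, bounded by $2\|u_0\|_{L^\infty}$. If a regular solution is bounded by $\tau^{-1/2}$ on an interval of length $\tau$, then $|\nabla^iu|\le C_i\tau^{-(i+1)/2}$ on the second half of that interval.
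\end{lemma}

\begin{lemma}[Geometric lemma]\label{geom}
Let $\mathbb K=\{(e_i\pm e_j)/\sqrt2:1\le i<j\le3\}$. There are linear forms $c_k$ with $c_k({\rm Id})=\frac12$ such that $R=\sum_{k\in\mathbb K}c_k(R)\,k\otimes k$ for all symmetric $R$. There are points $p_k$ such that distinct lines in the families $p_k+\mathbb Z^3+\R k$ are at distance at least $c>0$. The family with direction $k$ meets $k^\perp$ in a translated lattice of covolume $1/\sqrt2$.
\end{lemma}
\begin{proof}
The six matrices $k\otimes k$ form a basis and sum to $2\,{\rm Id}$. Each family is a closed curve in $\R^3/\mathbb Z^3$ of length $\sqrt2$, and generic translates of these curves are disjoint.
\end{proof}

The following proposition is proved in Section~\ref{planar}. Put $D=-2t\partial_t-x\cdot\nabla$.

\begin{proposition}[Long-lived planar flows]\label{block}
For every $M\ge1$ and every $A\ge A_0(M)$ there are smooth fields on $[A^{-M},\infty)\times\R^2$, namely scalars $P,\Pi$, a vector $Y$ and matrices $S,B,\mathfrak e$ with $S$ symmetric, with the following properties. The fields $W=\Div S$ and $\Theta=D\Pi+\Div Y$ satisfy
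\begin{gather}
\partial_tW-\Delta W+\Div(W\otimes W)+\nabla P=\Div\mathfrak e,\qquad\Div W=0,\label{B1}\\
(\partial_t-\Delta)\Pi=-P,\qquad(\partial_t-\Delta)Y=-\Theta W,\qquad\Theta W=\Div B,\label{B2}\\
\int_{\R^2}S\dd x=0,\qquad\Big|\int_{\R^2}\Pi\dd x-1\Big|\le\frac At .\label{B3}
\end{gather}
Each $f\in\{S,\Pi,B,tP,t^{-1/2}Y,A^Mt\mathfrak e\}$ satisfies
\begin{equation}\label{B4}
t^{a+b/2}|\partial_t^a\nabla^bf|\le A\min\{1,t^{-1}\}\langle x/\sqrt t\rangle^{-20},\qquad a+b\le6 .
\end{equation}
\end{proposition}

The point is that $M$ is arbitrary. A flow of size $A$ at time $A^{-M}$ is still nontrivial at times close to $1$, up to powers of $A$ that do not depend on $M$.

\section{Induction scheme}
\subsection{Parameters}
Fix $\sigma\in(0,\frac14]$ and $N=\lceil20/\sigma\rceil$. For small $\mu>0$ we set
\begin{equation}\label{par}
\begin{gathered}
g=\mu^N,\qquad h=\mu^8,\qquad\ell_*=h\sqrt g,\qquad\eta=\mu^5g,\qquad g_*=g^{4N},\\
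t_0=g_*^{3/\sigma},\qquad t_2=\mu^8,\qquad t_3=\mu^3,\qquad\Lambda=\log(1/t_0),\qquad A=\mu^{-a_0}.
\end{gathered}
\end{equation}
We write $f\la f'$ if $f\le A^Cf'$ with an absolute constant $C$. Only finitely many such constants occur. The absolute constant $a_0>0$ is chosen so that each of them satisfies $A^C\le\mu^{-1/10}$. Next, $M=M(\sigma)$ is chosen so that $A^{-M}\le t_0$. Finally $\mu\le\mu_0(\sigma)$ is small. In particular $A\ge A_0(M)$ and $\Lambda\le A^{1/2}$.

Throughout, $X$ denotes either $L^p_tL^q_x$ with $q\ge2$ and $\sigma_X:=\frac1p+\frac1q-\frac12\ge\sigma$, or $L^2_t\dot H^{1-2\sigma}$. In the second case we put $q=2$ and $\sigma_X=\sigma$.

\subsection{Iterative procedure}
Our Reynolds stresses are concentrated at finitely many times.

\begin{definition}
An \emph{impulsive solution} is a right-continuous field $u$ that is a regular solution except for finitely many jumps $u(t_i)-u(t_i-)=\PP\Div G_i$, with $G_i\in C^3_c(\R^3)$ symmetric. Its \emph{total stress} is $\mathfrak S(u)=\sum_i\|G_i\|_{L^1}$.
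\end{definition}

The iterative proposition replaces one jump by jumps of arbitrarily small total stress. Its first two estimates are uniform in the level $Q$.

\begin{proposition}\label{iter}
Let $Q\ge0$ be an integer, $0<\mu\le\mu_0$, $g=\mu^N$, $\varrho>0$ and $I=[t_*-\mu^3\varrho^2,t_*]$. Let $v$ be a regular solution on $I$ and let $G\in C_c^3(\R^3)$ be symmetric, with
\begin{equation}\label{hyp}
\varrho^{i+1}|\nabla^iv|\le1,\qquad\varrho^i|\nabla^iG|\le g\quad(0\le i\le3),\qquad|\supp G+B_\varrho|\le\V .
\end{equation}
Then there is an impulsive solution $u$ on $I$, with the same initial value as $v$, such that
\begin{gather}
u(t_*)=v(t_*)+\PP\Div(G+\mathcal E),\qquad\|\mathcal E\|_\V+\varrho\|\PP\Div\mathcal E\|_\V\le\mu g,\label{I1}\\
\|u-v\|_{X(I)}\le\mu\,(\V/\varrho^2)^{1/q}\varrho^{2\sigma_X}\quad\text{for all }X,\label{I2}\\
\mathfrak S(u)\le2^{-Q}\V .\label{I3}
\end{gather}
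\end{proposition}

\subsection{Proof of Theorem \ref{main}}
The solution $v$ is smooth for $t>0$. Hence we can fix $\varrho\le1$ with $T_2-\varrho^2>T_1$ such that $v$ satisfies \eqref{hyp} on $[T_2-\varrho^2,T_2]$. Fix a symmetric $G_0\in C_c^\infty(B_\varrho)$ with $\varrho^i|\nabla^iG_0|\le1$ for $i\le3$ and $\PP\Div G_0\ne0$. Let $u_Q$ be given by Proposition~\ref{iter} with $t_*=T_2$, $G=gG_0$ and $\V=|B_{2\varrho}|$. Extend it by $v$ to earlier times.

By \eqref{I1}, $u_Q(T_2)-v(T_2)=O(g)$ in $L^2\cap L^\infty$. For small $\mu$, \eqref{oseen} and Gronwall's inequality show that $u_Q$ extends to $[T_2,T]$ as a regular solution, with bounds independent of $Q$.

By \eqref{I2}, the sequence $u_Q$ is bounded in all the spaces of the theorem. By the equation and \eqref{I3}, it is bounded in $BV([0,T];H^{-3})$. By Simon's compactness theorem \cite{Simon}, a subsequence converges in $L^2([0,T];L^2_{\rm loc})$ to a field $u$ lying in the same spaces. The jumps contribute at most $2^{-Q}\V\|\nabla\phi\|_{L^\infty}$ to the weak formulation. Therefore $u$ is a weak solution.

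On $[T_2,T]$, $u$ is the regular solution whose datum is the weak limit of $u_Q(T_2)$. Hence
\[
\|u(T_2)-v(T_2)-g\,\PP\Div G_0\|_{L^2}\le C\mu g .
\]
For small $\mu$ this gives $0<\|u(T_2)-v(T_2)\|_{L^2}\lesssim g$. Letting $\mu\to0$ produces infinitely many solutions. \qed

\section{Proof of Proposition \ref{iter}}
For $Q=0$ we take $u=v$, followed by the jump $\PP\Div G$ at $t_*$. Assume now that the proposition holds at level $Q$, for all $\mu\le\mu_0$ and all data. The statement is invariant under the Navier--Stokes scaling, so we take $\varrho=1$ and $I=[0,t_3]$. We may assume $G\neq0$. We reach level $Q+1$ in three steps.
\begin{itemize}
\item Step 1: Perturbation. We add vortex tubes to $v$. They are switched on at time $t_0$, expand, decay, and leave behind $\PP\Div G$.
\item Step 2: Perturbation fluid. The small errors are absorbed by $\Wt$. The compactly supported stress is cancelled by the induction hypothesis.
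\item Step 3: Iterative estimates. We verify \eqref{I1}--\eqref{I3}.
\end{itemize}

\subsection{Perturbation}
\emph{Amplitudes.} Let $d$ be a mollification of $\dist(\cdot,\supp G)$ at scale $1$. With a large absolute constant $C_1$, put
\[
a_k=c_k(C_1ge^{-d}\,{\rm Id}+G),\qquad\ell_k=(h^2a_k/\sqrt2)^{1/2}.
\]
Then
\begin{equation}\label{amp}
a_k\asymp ge^{-d},\qquad|\nabla^i\log a_k|\lesssim1\ \ (1\le i\le3),\qquad\PP\Div\sum_ka_k\,k\otimes k=\PP\Div G .
\end{equation}

\emph{Tubes.} Dilate the lines of Lemma~\ref{geom} by $h$ and index them by $j$. For a line $z\mapsto X_j(z)$ with unit direction $k$, write $x=X_j(z)+x'$ with $x'\in k^\perp\simeq\R^2$. Set
\[
\ell(z)=\ell_k(X_j(z)),\qquad b(z)=v(0,X_j(z))=b_\perp+b_\parallel k .
\]
In this section a dot denotes $\partial_z$. For a field $f$ from Proposition~\ref{block} and $t\ge t_0$, let $[f]=f(t/\ell^2,(x'-tb_\perp)/\ell)$. Then
\begin{equation}\label{dz}
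\partial_z[f]=\dot\ell\ell^{-1}[Df]-t\,\dot b_\perp\cdot\nabla'[f].
\end{equation}
Define
\begin{gather*}
F_j=[S]+[\Pi]\,k\otimes k+\big(\dot\ell[Y]+t[\Pi]\dot b_\perp\big)\otimes k,\\
W_j=\ell^{-1}[W],\qquad\theta_j=\dot\ell\ell^{-1}[\Theta],\qquad P_j=\ell^{-2}[P].
\end{gather*}
By \eqref{dz}, $U_j:=\Div F_j=W_j+\theta_jk$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The principal perturbation, its incompressibility corrector and the approximate solution are
\[
F=\chi(t/t_0)\sum_jF_j,\qquad\Wp=\Div F,\qquad\Wc=\PP\Wp-\Wp,\qquad\tilde u=v+\Wp+\Wc .
\]

\subsubsection{Estimates for the perturbation}
We use the weights
\[
m(t)=\min\{1,\ell_*^2/t\},\quad\zeta=\min\{1,e^{\Lambda-d}\},\quad
\varpi_j=\zeta(X_j(z))\langle x'/\sqrt t\rangle^{-10},\quad\varpi=\sum_j\varpi_j ,
\]
and the norms
\[
\|f\|_t:=\|f\|_{\V(t)},\qquad\V(t)=\LL\min\{t,h^2\},\qquad\LL=\V h^{-2}.
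\]
The norm $\|\cdot\|_t$ is nonincreasing in $t$. Since $|\{d\le r\}|\lesssim(1+r)^3\V$, we have $\sum_j\int\zeta(X_j)\dd z\la\LL$. Hence $\|\varpi\|_{L^1}\la\LL t$ and $\varpi\lesssim1+t/h^2$. All lines except the nearest one together contribute at most $C\min\{(t/h^2)^5,t/h^2\}$ to $\varpi$. Since $mt\le h^2g$, we obtain
\begin{equation}\label{wt}
\|m\varpi\|_t\la m+g,\qquad\sum_{i\ne j}\varpi_i\varpi_j\lesssim(t/h^2)^2\varpi .
\end{equation}

For $t\ge t_0$ we have $\min\{1,\ell^2/t\}\lesssim m\,\zeta(X_j)$. By \eqref{dz}, a derivative in $z$ costs only a factor $\langle x'/\sqrt t\rangle$. So \eqref{B4} gives, with powers of $\langle x'/\sqrt t\rangle$ to spare,
\begin{equation}\label{tube}
|F_j|+|\partial_z^2F_j|+t|(\partial_t-\Delta)F_j|+\sqrt t|W_j|+|\theta_j|+|\partial_z\theta_j|+t|P_j|\la m\varpi_j .
\end{equation}
The last term in the definition of $F_j$ is the only non-symmetric one. It obeys the bounds for $F_j$ with an additional factor $\sqrt t$.

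\begin{proposition}[Estimates for $\Wp$ and $\Wc$]\label{pert}
For $t_0\le t\le t_2$,
\begin{equation}\label{wpc}
\sqrt t\,\|\Wp\|_t+\|\Wc\|_t\la m+g,\qquad\|\Wc\|_{L^\infty}\la m\sqrt t+g .
\end{equation}
Moreover,
\begin{equation}\label{out}
\Big\|F(t_2)-\sum_ka_k\,k\otimes k\Big\|_\V\la\mu^4g .
\end{equation}
\end{proposition}
\begin{proof}
The bound for $\Wp$ follows from \eqref{wt} and \eqref{tube}. Each $W_j$ is divergence-free, so
\[
\Wc=-\nabla\Delta^{-1}\Div\Big(\chi\sum_j\theta_jk\Big)=-\nabla\Delta^{-1}\Div\Div F .
\]
The first expression gives the $L^2$ bound. For the $L^\infty$ bound, split the kernel of $\nabla\Delta^{-1}$ smoothly at distance $1$. Use the first expression for the inner part and the second for the outer part. This gives
\[
|\Wc(x)|\la m\int\min\{|y|^{-2},|y|^{-4}\}\,\varpi(x-y)\dd y\lesssim m(\sqrt t+t/h^2),
\]
which proves \eqref{wpc}.

Now let $t=t_2$, so that $\sqrt t=h/\sqrt t=\mu^4$ and $\|m\varpi\|_\V\la g$. Put $\Xi=S+\Pi\,k\otimes k$. We replace $F_j(x)$ by $\Xi(t/\ell_k(x)^2,x'/\ell_k(x))$. Dropping the last term of $F_j$ and the shift $tb_\perp$ costs $\la\sqrt t\,m\varpi_j$. For $|x'|\le1$, replacing $\ell$ by $\ell_k(x)$ costs the same, because $|\log(\ell/\ell_k(x))|\lesssim|x'|$. For $|x'|\ge1$ both expressions are $\la\sqrt t\,m(\varpi_j+\zeta(x)\langle x'/\sqrt t\rangle^{-10})$. The sum of all these errors is $\la\mu^4g$ in $\|\cdot\|_\V$.

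For fixed $x$ and $k$, what remains is a Riemann sum over a lattice of covolume $h^2/\sqrt2$. It differs from $a_k(x)\int\Xi(t/\ell_k(x)^2,y)\dd y$ by $\la\zeta(x)\,gh/\sqrt t$. Now \eqref{out} follows from \eqref{B3}.
\end{proof}

\subsubsection{Estimates for the Reynolds stress}
Let $\mathcal K(r)$ be the compact set of points with $d\le2\Lambda$ that lie within distance $r$ of one of the lines. For $r\le h$, its $r$-neighborhood has volume $\la\LL r^2$.

\begin{proposition}[Estimates for the stress]\label{stress}
On $[0,t_2]$ we have
\[
\partial_t\tilde u-\Delta\tilde u+\PP\Div(\tilde u\otimes\tilde u)=\PP\Div(R+E).
\]
Here $R$ is symmetric and supported in $[t_0,2t_0]\times\mathcal K(\sqrt{t_0}/g)$, $E$ vanishes for $t<t_0$, and
\[
t\|R\|_t\la1,\qquad t\|E\|_t\le\mu^2\eta .
\]
\end{proposition}
\begin{proof}
By \eqref{B2}, $(\partial_t-\Delta)\Theta+\Div(\Theta W)=(2-D)P$. Together with \eqref{B1} and \eqref{dz}, this yields
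\[
(\partial_t+b_\perp\cdot\nabla'-\Delta')U_j+\Div(W_j\otimes U_j)+\nabla P_j=\Div\big(\ell^{-2}[\mathfrak e]-tP_j\dot b_\perp\otimes k\big).
\]
The role of $\theta_j$ is thus to balance the axial pressure gradient. We also have $\Div(W_j\otimes b)=0$ and
\[
\Div\big((b_\parallel+\theta_j)k\otimes W_j\big)=\partial_z(b_\parallel W_j+\theta_jW_j)=\Div\partial_z\big(b_\parallel[S]+\dot\ell\ell^{-1}[B]\big).
\]
Therefore
\[
(\partial_t-\Delta)U_j+\Div(U_j\otimes U_j+v\otimes U_j+U_j\otimes v)+\nabla P_j=\Div E_j,
\]
where
\begin{align*}
E_j={}&\ell^{-2}[\mathfrak e]-tP_j\dot b_\perp\otimes k-\partial_z^2F_j+(v-b)\otimes U_j+U_j\otimes(v-b)\\
&+\theta_jk\otimes\big(b+(b_\parallel+\theta_j)k\big)+\partial_z\big(b_\parallel[S]+\dot\ell\ell^{-1}[B]\big).
\end{align*}
Duhamel's formula and \eqref{hyp} give $|v-b|\lesssim\sqrt t+|x'|$. Since $A^{-M}\le t$, we find $|E_j|\la m\varpi_j$.

For $t\ge2t_0$ we take $R=0$ and
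\[
E=\sum_jE_j+\sum_{i\ne j}U_i\otimes U_j+(v+\Wp)\otimes\Wc+\Wc\otimes\tilde u .
\]
By \eqref{wt}, the second sum is $\la m^2th^{-4}\varpi\le m\varpi$. With \eqref{wpc} we get
\[
t\|E\|_t\la(t+g\sqrt t)(m+g)\lesssim\mu^8g .
\]

For $t_0\le t\le2t_0$, let $R$ be the symmetric part of $(\partial_t-\Delta)F+\Wp\otimes\Wp$, restricted to $\mathcal K(\sqrt{t_0}/g)$. Let $E$ consist of the rest of $(\partial_t-\Delta)F+\tilde u\otimes\tilde u-v\otimes v$. The antisymmetric part and the products containing $v$ or $\Wc$ contribute $\la\sqrt{t_0}$ to $t\|E\|_t$. The part outside $\mathcal K(\sqrt{t_0}/g)$ contributes $\la g^8$, by the decay of $\varpi$. The bound for $R$ follows from \eqref{tube}.
\end{proof}

\subsection{The incompressible perturbation fluid}
Let $C_2$ be a large absolute constant and $t_1=A^{C_2}\ell_*^2$. Following \cite{MNY}, we split
\[
\tilde u=\ul+\un,\qquad\ul=\mathbf 1_{\{t\le t_1\}}\mathbf 1_{\mathcal K(A^{C_2}\sqrt t)}\,\Wp .
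\]
For $t\le t_1$ the weight $\varpi$ is small outside $\mathcal K(A^{C_2}\sqrt t)$, and for $t\ge t_1$ the factor $m+g$ is small. So we can fix $C_2$ such that
\begin{equation}\label{split}
\sqrt t\,\|\ul\|_{L^\infty}\la1,\qquad\sqrt t\,\|\un\|_{L^\infty}\le A^{-1}\qquad(t\le t_2).
\end{equation}

Let $\alpha=A^{-C_3}$, with an absolute constant $C_3$ chosen below. Define $s_0=t_0$ and $s_{i+1}=s_i+\tau_i$, where
\[
\tau_i=\alpha g_*t_0\ \text{ if }s_i<2t_0\ \text{ (\emph{early steps})},\qquad
\tau_i=\alpha s_i\ \text{ if }s_i\ge2t_0\ \text{ (\emph{late steps})}.
\]
We stop once $s_{i+1}\ge t_1$. There are $\la g_*^{-1}$ early steps and $\la1$ late steps. Put $s_i^*=s_{i+1}+\tau_i/2$, so that $s_i^*-s_{i-1}^*\ge\tau_i$.

We construct a field $\bar u$ that starts from $v(0)$ and is a regular solution except for jumps at the times $s_i^*$. Write
\[
\Wt=\bar u-\tilde u,\qquad\mathcal R=R+\ul\otimes\Wt+\Wt\otimes\ul .
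\]
The stress $\mathcal R$ is symmetric and compactly supported. Given $\bar u$ on $[0,s_i^*)$, set
\[
H_i=\int_{s_i}^{s_{i+1}}e^{(s_i^*-s)\Delta}\mathcal R(s)\dd s,\qquad G_i=\chi_iH_i .
\]
Here $\chi_i$ is a cutoff with $|\nabla^l\chi_i|\lesssim\tau_i^{-l/2}$. It equals $1$ within distance $\Lambda\sqrt{\tau_i}$ of the spatial support of $\mathcal R|_{[s_i,s_{i+1}]}$ and vanishes beyond twice that distance.

We apply the level $Q$ statement to $(\bar u,G_i)$, with final time $s_i^*$, scale $\varrho_i=c\sqrt{\tau_i}$, and
\begin{equation}\label{child}
\begin{array}{llll}
\text{early steps:}&g_i=g_*,&\mu_i=g^4,&\V_i=A^C\LL t_0g^{-2},\\[2pt]
\text{late steps:}&g_i=\eta,&\mu_i=\eta^{1/N},&\V_i=A^C\LL s_i .
\end{array}
\end{equation}
In both cases $g_i=\mu_i^N$ and $\mu_i\le\mu$. This gives an impulsive solution $u_i$ on an interval $I_i\subset(s_i^*-\tau_i,s_i^*]$, and an error $\mathcal E_i$. We continue $\bar u$ from
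\[
\bar u(s_i^*):=u_i(s_i^*)=\bar u(s_i^*-)+\PP\Div(G_i+\mathcal E_i).
\]

\begin{proposition}[Estimates for $\Wt$]\label{fluid}
This procedure is well defined up to time $t_2$, and
\begin{equation}\label{boot}
\sqrt t\,\|\Wt(t)\|_t\le\eta .
\end{equation}
Moreover, $\Wt(t_2)=\PP\Div H$ with $\|H\|_\V\le\eta$.
\end{proposition}
\begin{proof}
We have $\Wt=0$ for $t\le t_0$. Assume that \eqref{boot} holds before time $t$. We show that it holds at time $t$, after the jump if there is one, with $\eta/2$ in place of $\eta$. Continuity between the jumps and Lemma~\ref{regular} then prove \eqref{boot} on $[0,t_2]$.

Before time $t$ we have $\sqrt s\|\bar u\|_{L^\infty}\la1$. Also $s\|\mathcal R\|_s\la1$ on early steps and $s\|\mathcal R\|_s\la\eta$ on late steps. These bounds do not depend on $C_3$. If $C_3$ is large and $c$ is small, Lemma~\ref{regular} and the smoothing of the heat kernel show that \eqref{hyp} holds with the parameters \eqref{child}. So all jumps up to time $t$ are defined.

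The perturbation fluid solves
\begin{gather*}
(\partial_t-\Delta)\Wt=-\PP\Div(\mathcal N+\mathcal R)+\sum_i\delta_{s_i^*}\,\PP\Div(G_i+\mathcal E_i),\\
\mathcal N=E+\un\otimes\Wt+\Wt\otimes\un+\Wt\otimes\Wt .
\end{gather*}
In Duhamel's formula, $H_i$ cancels the contribution of $\mathcal R|_{[s_i,s_{i+1}]}$ exactly. With $\mathcal E_i'=\mathcal E_i-(1-\chi_i)H_i$, we get
\begin{equation}\label{duh}
\Wt(t)=-\int_{t_0}^te^{(t-s)\Delta}\PP\Div\big(\mathcal N+\mathbf 1_{J(t)}\mathcal R\big)\dd s+\sum_{s_i^*\le t}e^{(t-s_i^*)\Delta}\PP\Div\mathcal E_i' ,
\end{equation}
where $J(t)$ is the union of the at most two steps with $s_i\le t<s_i^*$. We estimate the three contributions, using \eqref{oseen} and
\[
\int_{t_0}^t\frac{\dd s}{s\sqrt{t-s}}\lesssim\frac\Lambda{\sqrt t}.
\]

First, Proposition~\ref{stress} and \eqref{split} give $s\|\mathcal N\|_s\lesssim\eta/A$. So $\mathcal N$ contributes at most $C\Lambda\eta/A$ to $\sqrt t\|\Wt\|_t$.

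Second, $\mathbf 1_{J(t)}\mathcal R$ contributes at most $A^C\sqrt\alpha\,(\eta+\sqrt{g_*})$, with $C$ independent of $C_3$. We fix $C_3$ so that this is at most $\eta/4$.

Third, we claim that
\begin{equation}\label{kickerr}
\|\mathcal E_i'\|_{s_i}+\sqrt{\tau_i}\,\|\PP\Div\mathcal E_i'\|_{s_i}\la\mu\eta\,\tau_i/s_i .
\end{equation}
For $\mathcal E_i$ we use \eqref{I1}. It gives the bound $\la\mu\eta$ on late steps and $\la g^{-1}g^4g_*$ on early steps, and both imply \eqref{kickerr}. In $(1-\chi_i)H_i$ only the part of the heat kernel with $|x|\ge\Lambda\sqrt{\tau_i}$ occurs. This term and its derivatives therefore gain a factor $e^{-c\Lambda^2}$, which is smaller than every power of $\mu$. This proves \eqref{kickerr}. Consequently the sum in \eqref{duh} has norm
\[
\la\mu\eta\sum_{s_i^*\le t}\frac{\tau_i}{s_i\sqrt{t-s_i^*+\tau_i}}\lesssim\frac{\mu\eta\Lambda}{\sqrt t}.
\]

Altogether $\sqrt t\|\Wt(t)\|_t\le\eta/2$. At $t=t_2$ the set $J(t)$ is empty. Taking $\PP\Div$ out of \eqref{duh} then gives $H$, with $\|H\|_\V\le C\Lambda\eta/A+A^C\Lambda\mu\eta\le\eta$.
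\end{proof}

\subsection{Iterative estimates at level $Q+1$}
We continue $\bar u$ as a regular solution on $[t_2,t_3]$ and put $w=\bar u-v$. By Propositions~\ref{pert} and~\ref{fluid}, $\|w(t_2)\|_\V\la\mu^{-4}g$. By Lemma~\ref{regular} and \eqref{oseen}, $\bar u$ exists and is bounded by an absolute constant on $[t_2,t_3]$, and the bound on $w$ persists there. Thus
\begin{equation}\label{wall}
\sqrt t\,\|w(t)\|_t\la m(t)+\mu^{-4}g,\qquad t_0\le t\le t_3 .
\end{equation}
Define $u=u_i$ on the disjoint intervals $I_i$, and $u=\bar u$ elsewhere. Then $u$ is an impulsive solution whose only jumps are those of the $u_i$.

\emph{Proof of \eqref{I1}.}
Let $y=w-\PP\Div G$. By \eqref{amp}, \eqref{out} and Proposition~\ref{fluid}, $y(t_2)=\PP\Div H'$ with $\|H'\|_\V\le\mu^3g$. On $[t_2,t_3]$,
\[
(\partial_t-\Delta)y=\PP\Div(\Delta G-\bar u\otimes w-w\otimes v),
\]
and the stress on the right has norm $\lesssim g+\|y\|_\V$. Hence
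\[
\|y(t_2+s)\|_\V\lesssim\mu^3g\,s^{-1/2}+g\,s^{1/2}.
\]
So $\|y(t_3)\|_\V\lesssim\mu^{3/2}g$. Duhamel's formula also gives $y(t_3)=\PP\Div\mathcal E$ with $\|\mathcal E\|_\V\lesssim\mu^3g$. This proves \eqref{I1}.

\emph{Proof of \eqref{I2}.}
Cover $[t_0,t_3]$ by $O(\Lambda)$ intervals $[t,2t]$. On each of them, \eqref{wall} and $\V(t)\le\LL t$ give, for $X=L^p_tL^q_x$,
\[
\|w\|_X\la\LL^{1/q}t^{\sigma_X}(m+\mu^{-4}g)\lesssim\LL^{1/q}g^\sigma .
\]
Suppose that the interval contains $n_t$ jumps of $\bar u$. The energy identity for $w$ between the jumps gives $\int\|\nabla w\|_{L^2}^2\lesssim(1+n_t)\sup\|w\|_{L^2}^2$. By interpolation,
\[
\|w\|_{L^2\dot H^{1-2\sigma}}\la(1+n_t)^{1/2}\LL^{1/2}t^\sigma(m+\mu^{-4}g)\la\LL^{1/2}g^\sigma .
\]
Here we used that $n_t\la1$ for $t\ge3t_0$, while $n_t\la g_*^{-1}$ and $t^\sigma\lesssim g_*^3$ for $t\le3t_0$.

By the induction hypothesis and \eqref{child},
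\[
\sum_i\|u_i-\bar u\|_{X(I_i)}\la\LL^{1/q}t_1^\sigma+g_*^{-1}\big(\LL g^{-2}g_*^{-1}\big)^{1/q}t_0^\sigma\la\LL^{1/q}g^\sigma .
\]
This is where the long lifetime is used: it allows $t_0$ to be small enough to pay for the early steps. Since $\LL^{1/q}\le\mu^{-8}\V^{1/q}$ and $g^\sigma\le\mu^{20}$, we obtain \eqref{I2}.

\emph{Proof of \eqref{I3}.}
We have $\sum_i\V_i\la\LL t_1+\LL t_0g^{-2}g_*^{-1}\la g\V$. Hence $\mathfrak S(u)\le2^{-Q}\sum_i\V_i\le2^{-Q-1}\V$. This completes the proof of Proposition~\ref{iter}. \qed

\section{Proof of Proposition \ref{block}}\label{planar}
The notation in this section is independent of Sections 3 and 4. There are again three steps. We reduce the motion of viscous vortices to a perturbed point vortex system, find an expanding solution of that system, and then let the resulting flow decay.

Identify $\R^2$ with $\mathbb C$ and put $K(x)=x^\perp/|x|^2$. Let $n$ be large and
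\[
\eps=\exp(-\log^2n).
\]
We use $5n$ vortices. Five of them, $z_1,z_2,z_3,z_+,z_-$, have strengths $\gamma=\kappa,-2\kappa,\kappa,1,-1$, where $\kappa$ is a large absolute constant. The others are their rotations by multiples of $2\pi/n$. An object is \emph{$n$-symmetric} if it is equivariant under these rotations.

\subsection{Viscous vortices}
With $s=\log t$ and $z_i(t)=\sqrt t\,Z_i(s)$, we look for a vorticity
\begin{equation}\label{ans}
\omega(t,x)=\frac{2\pi}{\eps^2t}\sum_i\gamma_i\,\Omega_i\Big(s,\frac x{\sqrt t}-\frac{Z_i}\eps\Big),\qquad\int\Omega_i\dd\xi=1 .
\end{equation}
Put $\mathcal F=\Delta+\frac12\xi\cdot\nabla+1$ and $\mathsf v_i=\partial_sZ_i+\frac12Z_i$. The planar vorticity equation with unit viscosity holds if, for every $i$,
\begin{gather}
\eps^2(\partial_s-\mathcal F)\Omega_i+\big(\gamma_iK*\Omega_i+\eps(\mathsf U_i-\mathsf v_i)\big)\cdot\nabla\Omega_i=0,\label{prof}\\
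\mathsf U_i(\xi)=\sum_{l\ne i}\gamma_l\int K\big(Z_i-Z_l+\eps(\xi-\xi')\big)\Omega_l(\xi')\dd\xi' .\notag
\end{gather}
Let $\Omega^0=(4\pi)^{-1}e^{-|\xi|^2/4}$ and $\mathcal B\Omega=(K*\Omega^0)\cdot\nabla\Omega+(K*\Omega)\cdot\nabla\Omega^0$. The next lemma is a version of a result in \cite{Gallay} for the Schwartz space $\mathcal S$.

\begin{lemma}\label{inv}
The operator $\mathcal B$ has a continuous inverse on the space of Schwartz functions with zero angular mean and zero first moments.
\end{lemma}
\begin{proof}
Use polar coordinates $(r,\vartheta)$. Put $\mathsf a=(1-e^{-r^2/4})/r^2$, $\mathsf h=\pi\Omega^0/\mathsf a$ and $\Delta\phi=2\pi\Omega$. The equation $\mathcal B\Omega=f$ becomes
\[
(\Delta+\mathsf h)\phi=2\pi\mathsf a^{-1}\partial_\vartheta^{-1}f\in\mathcal S .
\]
On functions in $\dot H^1$ with zero angular mean, $\Delta+\mathsf h$ is a compact perturbation of $\Delta$. In the first angular mode it has the positive null function $r\mathsf a$. Hence it is nonpositive in that mode and negative in all higher modes, and its kernel is spanned by $\mathsf a\xi_1$ and $\mathsf a\xi_2$. The solvability condition is therefore $\int\xi f=0$. Since $\mathsf h\in\mathcal S$, elliptic regularity gives $\Omega\in\mathcal S$, continuously in $f$. Subtracting multiples of $\partial_1\Omega^0,\partial_2\Omega^0\in\ker\mathcal B$ removes the first moments and makes the solution unique.
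\end{proof}

Call a path $Z$ on a subinterval $[0,s_1]$ of $[0,\sqrt n]$ \emph{admissible} if $|Z_i|<n$ and $|Z_i-Z_l|>n^{-21}$ for $i\neq l$.

\begin{lemma}\label{visc}
Fix $k_0\ge2$. There are rotation-equivariant $C^1$ functionals $\mathfrak h_i$ of admissible paths, whose values at $s$ depend only on $Z|_{[0,s]}$, with the following property. For every admissible solution of
\begin{equation}\label{PV}
\dot z_i=\sum_{l\ne i}\gamma_lK(z_i-z_l)+t^{-1/2}\mathfrak h_i
\end{equation}
there are profiles $\Omega_i=\Omega^0+O(\eps)$ of mass one for which the left side of \eqref{prof} is $O(\eps^{k_0})$. Both bounds hold in $\mathcal S$, with any fixed number of $s$-derivatives. The $\mathfrak h_i$, their derivatives with respect to the path in the supremum norm, and their $s$-derivatives along solutions are smaller than every power of $1/n$.
\end{lemma}
\begin{proof}
We first work with formal series $\Omega_i=\Omega^0+\sum_{k\ge2}\eps^k\Omega_i^k$, in which each $\Omega_i^k$ has zero mass and zero first moments. Taylor expansion turns $\mathsf U_i$ into a series whose coefficients are divergence-free polynomials in $\xi$. We set $\mathsf v_i=\int\mathsf U_i\Omega_i$, so that $\mathsf U_i-\mathsf v_i=O(\eps)$.

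The coefficients will be built from fixed Schwartz functions, $Z_i(s)$ and $\partial^aK(Z_i(s)-Z_l(s))$, by means of continuous multilinear maps and the operator
\[
\mathcal Tf(s)=\int_0^se^{(s-s')\mathcal F}f(s')\dd s' .
\]
We differentiate such expressions formally by the rules $\partial_sZ_i=\mathsf v_i-\frac12Z_i$ and $\partial_s\mathcal Tf=\mathcal F\mathcal Tf+f$. This produces series of expressions of the same type.

The coefficient of $\eps^k$ in \eqref{prof} has the form
\begin{equation}\label{ordk}
\gamma_i\mathcal B\Omega_i^k+(\partial_s^0-\mathcal F)\Omega_i^{k-2}+\mathcal N_i^k .
\end{equation}
Here $\partial_s^0$ is the leading part of the formal derivative, and $\mathcal N_i^k$ has zero mass and involves only profiles of order at most $k-2$. A transport term with divergence-free velocity has zero angular mean if either its stream function or the transported function is radial. Hence the angular mean $\overline{\mathcal N_i^k}$ does not depend on the radial parts of the profiles of order $k-2$, and it vanishes for $k=2,3$.

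For $k\ge4$ we define the radial part of $\Omega_i^{k-2}$ to be $-\mathcal T\overline{\mathcal N_i^k}$. This does not affect lower orders, since $\mathcal B$ annihilates radial functions. The sum of the last two terms in \eqref{ordk} then has zero angular mean. It also has zero first moments, because $\int(K*\Omega_i)\Omega_i=0$ and $\int(\mathsf U_i-\mathsf v_i)\Omega_i=0$. Lemma~\ref{inv} now determines the non-radial part of $\Omega_i^k$ so that \eqref{ordk} vanishes.

The operators $e^{s\mathcal F}$, $s\ge0$, are equicontinuous on $\mathcal S$. So on admissible paths every coefficient, and its derivative with respect to the path, is bounded by a power of $n$ in each seminorm. Truncate $\Omega_i$ and $\mathsf v_i$ at order $k_0$, setting the undetermined radial parts to zero. Let $\mathfrak h_i$ be the part of the truncated $\mathsf v_i$ of positive order. The Taylor remainder of order $k$ in $\mathsf U_i$ is $O(n^C\eps^{k-1}\langle\xi\rangle^C)$ for all $\xi$, together with its derivatives, and it multiplies a Schwartz function. The lemma follows, since $\eps n^C\to0$ for every $C$.
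\end{proof}

Equation \eqref{PV} is a Volterra equation with a $C^1$ right side. Its solutions are unique, depend in a $C^1$ way on the data, and remain $n$-symmetric as long as they are admissible.

\subsection{An expanding configuration}
\begin{proposition}\label{engine}
There is $\kappa$ such that, for every $k_0$ and all large $n$, \eqref{PV} has an admissible $n$-symmetric solution on $1\le t\le e^{\sqrt n}$.
\end{proposition}
\begin{proof}
For $a=1,2,3$, the rotations of $z_a$ form \emph{ring $a$}, of radius $r_a=|z_a|$. The dipole has center $q=\frac12(z_++z_-)$, separation $w=z_+-z_-$, width $\delta=|w|$ and heading $\mathbf e=-w^\perp/\delta$, with angle $\beta$. On its own it moves with velocity $\mathbf e/\delta$. For a ring vortex $z_*$ of strength $\Gamma$, put
\[
y=q-z_*,\qquad j=\frac{y\cdot w}{\Gamma\delta^2}.
\]
The \emph{gate} of $z_*$ is the set $|y|=L|\Gamma|\delta$. We choose first $L$, then $\kappa$, and finally $n$ large.

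We follow a one-parameter family of solutions and shrink the parameter interval after each collision. A prime denotes the derivative in the parameter. In Steps 1--3 we assume that
\begin{equation}\label{stand}
r_1^2:r_2^2:r_3^2\ \text{ is within one percent of }1:2:3,\qquad r_2^2\asymp t,\qquad\delta\asymp n^{-20}r_2 ,
\end{equation}
with constants independent of $n$, and we rescale so that $r_2=1$. Step 4 propagates \eqref{stand}.

\smallskip\emph{Step 1: Collisions.}
Suppose that the dipole enters a gate with width $\delta$. Write $w=\delta\mathsf w$ and $y=|\Gamma|\delta\mathsf y$, and measure time in units of $|\Gamma|\delta^2$. Let $\varsigma=\operatorname{sign}\Gamma$. On compact subsets of $\{\mathsf y\ne0,\mathsf w\ne0\}$, \eqref{PV} is a $C^1$ perturbation, of size $O(\kappa^{-1})+o_n(1)$, of
\[
\dot{\mathsf y}=-K(\mathsf w)+\varsigma K(\mathsf y),\qquad\dot{\mathsf w}=\varsigma(\mathsf w\cdot\nabla)K(\mathsf y).
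\]
Write $\mathsf y=re^{i\vartheta}$. The limit system conserves $\varsigma\,\mathsf y\cdot\mathsf w$, which equals the entry value $j$, and also $j/r^2-\log|\mathsf w|$. Therefore
\[
|\mathsf w|=e^{j/r^2-j/L^2},\qquad\dot r^2=\frac{r^2|\mathsf w|^2-j^2}{r^2|\mathsf w|^4},\qquad r^2\dot\vartheta=\varsigma\Big(1-\frac j{|\mathsf w|^2}\Big).
\]
For $j>0$, the function $r^2|\mathsf w|^2-j^2$ has a nondegenerate minimum at $r^2=2j$. The minimum value is $2eje^{-2j/L^2}-j^2$, and it has a simple zero at some $j_c=2e+O(L^{-2})$.

For $j$ slightly larger than $j_c$, the dipole turns around and leaves the gate with the same width and the same $j$. Its heading has been rotated by an angle $\Psi(j)$, which equals $\int\dot\vartheta$ up to a smooth function of $j$. At $j=j_c$ and $r^2=2j_c$ we have $r^2\dot\vartheta=-\varsigma\ne0$. By the Morse lemma, the singular part of $\int\dot\vartheta$ has the form $\int_{\sqrt\varepsilon}^{c}\phi(\rho,j)(\rho^2-\varepsilon)^{-1/2}\dd\rho$, where $\varepsilon$ vanishes simply at $j_c$, $\phi$ is smooth and $\phi(0,j_c)\neq0$. The substitution $\rho^2=\varepsilon+u^2$ shows that $|\partial_j\Psi|\asymp(j-j_c)^{-1}$. So we can fix $[j_1,j_2]\subset(j_c,6)$ on which $|\partial_j\Psi|\ge10$ and $\Psi$ varies by at least $20$.

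Suppose that at entry $j\in[j_1,j_2]$ and
\begin{equation}\label{in}
|(\log w)'|\le\tfrac1{10}|j'|,\qquad\max_a|z_a'|\le\kappa^{-1}\delta|j'| .
\end{equation}
During the collision the ring vortices move by $O_L(\delta/\kappa)$, with parameter derivative $O_L(\delta|j'|/\kappa)$. By smooth dependence on a bounded time interval, for $\kappa$ and $n$ large we have $|\beta'|\ge5|j'_{\rm in}|$ at exit, and
\begin{equation}\label{cone}
|j|\le10,\qquad|j'|+|(\log\delta)'|\le|\beta'|,\qquad\max_a|z_a'|\le\delta|\beta'| .
\end{equation}
If $j_{\rm in}$ runs monotonically through $[j_1,j_2]$, then $\beta$ makes at least two full turns at exit.

A \emph{departure} towards a neighboring ring, with sign $\pm$, is a parameter interval with the following properties. The dipole leaves the gate of a fixed vortex $z_*$ at a time $t_d$, with $\beta'\ne0$ and \eqref{cone}. The radial component of $\mathbf e$ points towards the neighboring ring, and $\pm z_*\cdot\mathbf e^\perp/|z_*|$ has range $[\frac1{10},\frac15]$. By \eqref{cone}, the ring vortices vary by only $O(\delta)$ over such an interval. After a collision as above, a departure with any prescribed direction and sign is obtained by restricting the parameter.

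\smallskip\emph{Step 2: Flights.}
Consider a departure. In Steps 2 and 3 the implied constants do not depend on $L$ or $\kappa$. Let $d$ be the distance from $q$ to the nearest ring vortex. Put $d_0=L\kappa\delta$ and $\Sigma_k=\kappa d^{-k}+n^5$. Between the rings and for $d\gtrsim d_0$,
\begin{equation}\label{fl}
\dot q=\frac{\mathbf e}\delta+O(\Sigma_1),\qquad\frac{\dd}{\dd t}\log w=O(\Sigma_2),\qquad\dot z_a=O(\delta d^{-2}+n^5).
\end{equation}
Use $x=(t-t_d)/\delta(t_d)$ as the variable along the flight, and let $x_*$ be its final value. The ray with the initial heading crosses the annulus transversally. As long as $\log w$ stays close to its initial value, we thus have
\begin{equation}\label{dlow}
d\gtrsim d_0+\min\{x,x_*-x\},\qquad\text{and hence}\qquad\int\Sigma_2\dd t\lesssim L^{-1}.
\end{equation}
By continuity, $w$ is constant and $q$ moves in a straight line, up to relative errors $O(L^{-1})$. This holds until $q$ comes within distance $10d_0$ of the circle carrying the target ring.

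As the parameter varies, this arrival point sweeps an arc of length $\gtrsim1$, while the target ring is fixed up to $o(1/n)$. Choose a vortex $z_*$ of the target ring next to the middle of the arc. On a parameter subinterval, the value of $j$ relative to $z_*$ at that moment runs through $[-\sqrt L,\sqrt L]$. For these parameters the dipole crosses the gate of $z_*$ transversally after a further distance $O(d_0)$. On this last piece \eqref{dlow} remains valid and $j$ changes by $O(1)$. Hence, on a smaller subinterval, the entry value of $j$ has range $[j_1,j_2]$. Also $x_*\asymp1$.

\smallskip\emph{Step 3: Derivatives along a flight.}
We now verify \eqref{in}. Let $b=|\beta'|$ at departure, and differentiate at fixed $t-t_d$. Put
\[
\lambda=(\log w)',\qquad\mathfrak q=|q'|+\max_a|z_a'|+\delta|\lambda| .
\]
Since $\mathbf e/\delta=-i/\bar w$, the linearization of \eqref{PV} gives
\begin{gather*}
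\dot q'=-\bar\lambda\,\frac{\mathbf e}\delta+O(\Sigma_2\mathfrak q),\qquad\dot\lambda=O(\Sigma_2|\lambda|+\Sigma_3\mathfrak q),\\
\dot z_a'=O\big(\delta d^{-2}|\lambda|+(\delta d^{-3}+n^5)\mathfrak q\big).
\end{gather*}
By \eqref{cone}, initially $\lambda_0=(\log\delta)'+i\beta'=O(b)$ and $\mathfrak q\lesssim d_0b$. We insert the bounds $\mathfrak q\lesssim(d_0+x)b$ and $|\lambda|\lesssim b(1+\kappa\delta x(d_0+x_*-x)^{-2})$ on the right and integrate with \eqref{dlow}. This yields
\begin{gather*}
|\lambda-\lambda_0|\lesssim b\Big(\frac1L+\frac{\kappa\delta x}{(d_0+x_*-x)^2}\Big),\\
|q'+\bar\lambda_0x\,\mathbf e|\lesssim\Big(d_0+\frac xL\Big)b,\qquad|z_a'|\lesssim\Big(\delta+\frac x{(L\kappa)^2}\Big)b .
\end{gather*}
For large $L$ these estimates close the continuity argument.

At $x=x_*$, the component of $q'$ along $\mathbf e^\perp$ is $\beta'x_*+O(b/L)$. Passing from fixed $t-t_d$ to the entry time adds a shift $O(b)$ in $x$. By \eqref{fl}, this changes neither that component nor the bounds for $\lambda$ and $z_a'$. Since $j=y\cdot\mathbf e^\perp/(\Gamma\delta)$ and $|y|\lesssim d_0$, at entry we have
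\[
j'=\frac{\beta'x_*+O(b/L)}{\Gamma\delta},\qquad|\lambda|\lesssim\frac{|j'|}{L^2},\qquad|z_a'|\lesssim\frac{\delta|j'|}{L^2\kappa}.
\]
So $j$ is monotone and \eqref{in} holds. By Step 1, every departure contains a departure from the target ring with any prescribed direction and sign, and $|\beta'|$ at least doubles from one departure to the next.

It remains to justify omitting the derivative of $\mathfrak h_i$ in Steps 1 and 3. Because of the doubling, the contributions of earlier flights and collisions form a geometric series. All speeds are $O(1/\delta)$. Hence $|t_d'|/t_d$ and the supremum of $|Z'|$ over the past are at most $n^{C}b$ during a flight, and at most $n^C|j'_{\rm in}|$ during a collision, with a fixed $C$. By Lemma~\ref{visc}, the omitted terms are then smaller than every power of $1/n$ times $b$, respectively $|j'_{\rm in}|$. They are absorbed in the same continuity arguments.

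\smallskip\emph{Step 4: The itinerary.}
At $t=1$ take $r_a^2=a$ and $\delta=n^{-20}$. Place the dipole on the gate of $z_2$, leaving it with $j=j_1$, and use its heading as the parameter. This gives a departure.

An \emph{excursion to ring $a\in\{1,3\}$} is a flight from ring $2$ to ring $a$ with sign $+$, followed by a flight back with sign $-$, together with the two collisions. It takes a time $\asymp\delta r_2$. Constants may now depend on $L$ and $\kappa$.

The radial velocity induced by a regular $n$-gon is $O(e^{-cn}/r_2)$ at points whose radius differs from that of the polygon by a fixed factor. Consider the circle midway between rings $2$ and $a$. Up to negligible errors, $r_a$ is constant while the dipole is on the side of ring $2$. While it is on the other side, the angular impulse
\[
\kappa r_a^2+|z_+|^2-|z_-|^2=\kappa r_a^2+2\delta\,q\cdot\mathbf e^\perp
\]
is constant. By Step 2, $q\cdot\mathbf e^\perp\asymp r_2$ at the first crossing and $-q\cdot\mathbf e^\perp\asymp r_2$ at the second. So the excursion increases $r_a^2$ by an amount $\asymp\delta r_2$, and it changes $r_{4-a}^2$ by $o(\delta r_2)$. In particular, $r_1^2+r_3^2\asymp t$.

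The point vortex system conserves $\sum\gamma_i|z_i|^2$ and $\mathcal H=\sum_{i<l}\gamma_i\gamma_l\log|z_i-z_l|$. Along \eqref{PV} they change by $o(t)$ and $o(1)$, respectively. The first gives
\begin{equation}\label{ang}
r_1^2-2r_2^2+r_3^2=o(t).
\end{equation}
For the second we use $\prod_{\zeta^n=1}(z-\zeta\tilde z)=z^n-\tilde z^n$. At departure times,
\[
\frac{\mathcal H}n=-\log\delta-\frac{n\kappa^2}2\log\frac{r_3}{r_1}-\frac{\kappa^2}2\log(r_1r_2^4r_3)+c_n+O(1),
\]
where $c_n$ depends only on $n$ and $\kappa$. Thus
\begin{equation}\label{width}
\log\frac{n^{20}\delta}{r_2}=\Phi(1)-\Phi(t)+O(1),\qquad
\Phi=\frac{n\kappa^2}2\log\frac{r_3}{r_1}+\frac{\kappa^2}2\log(r_1r_2^4r_3)+\log r_2 .
\end{equation}
Over one excursion, $r_2^2$ changes by $O(\delta r_2)$, by the balance of angular impulse. So for large $n$ an excursion to ring $1$ decreases $\Phi$ and an excursion to ring $3$ increases it, in both cases by $O(n^{-19})$. The oscillation of $\Phi$ over a departure interval is also $O(n^{-19})$.

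We choose ring $1$ if $\Phi\ge\Phi(1)$ at the midpoint of the current interval, and ring $3$ otherwise. Then $|\Phi-\Phi(1)|\le1$ at all departures. By \eqref{width}, $\delta\asymp n^{-20}r_2$. Moreover $\log(r_3^2/r_1^2)=\log3+O((1+\log t)/n)$. With \eqref{ang}, this propagates \eqref{stand} for $t\le e^{\sqrt n}$.

That time is reached after finitely many excursions, and we take any parameter in the last interval. All mutual distances stay $\gtrsim n^{-20}\sqrt t$, so the solution is admissible.
\end{proof}

\subsection{Decay of the flow and conclusion}
Now $f\la f'$ means $f\le\eps^{-C}f'$ for large $n$, where \emph{$C$ does not depend on $k_0$}. We write $f\in\OO(\mathfrak m)$ if, for each $a,b,k$,
\[
t^{a+b/2}|\partial_t^a\nabla^bf|\la\mathfrak m(t)\langle x/\sqrt t\rangle^{-k}.
\]
The constant $C$ may depend on $a,b,k$, and the threshold for $n$ may also depend on $k_0$. Our weights satisfy $\mathfrak m(1)\le1$ and $\mathfrak m(t)\asymp\mathfrak m(t')$ for $t\asymp t'$. We use two facts.

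\smallskip
(a) \emph{If $f\in\OO(\mathfrak m)$ is an $n$-symmetric scalar with zero integral, then $\Delta^{-1}f\in\OO(t\mathfrak m)$.} Indeed, $f$ is orthogonal to all harmonic polynomials of degree less than $n$, so the multipole expansion of $\Delta^{-1}f$ vanishes to that order.

\smallskip
(b) \emph{Let $V$ be divergence-free with $t^{a+(b+1)/2}|\partial_t^a\nabla^bV|\la1$. Let $(\partial_t-\Delta+V\cdot\nabla)\theta\in\OO(\mathfrak m/t)$, and let $\theta(1)$ obey the spatial bounds of $\OO(1)$. Then $\theta\in\OO(\mathfrak M/t)$, where $\mathfrak M=1+\int_1^t\mathfrak m$.} To see this, put $M_k=\int(t+|x|^2)^{k/2}|\theta|\dd x$. Then $M_0\la\mathfrak M$, and $\dot M_k\la t^{-1/2}M_{k-1}+t^{k/2}\mathfrak m$ for $k\ge1$. By induction, $M_k\la t^{k/2}\mathfrak M$. Local parabolic estimates on cylinders of radius $\eps^C\sqrt t$ give the claim.

\smallskip
Let $\omega$ be given by \eqref{ans}, Lemma~\ref{visc} and Proposition~\ref{engine}. It is $n$-symmetric, has zero integral and belongs to $\OO(t^{-1})$. It solves the vorticity equation with a force $f\in\OO(\eps^{k_0}t^{-2})$. The quantity $c(t)=\frac14\int|x|^2\omega$ satisfies $4\dot c=\int|x|^2f$. Hence $|c|\la\eps^{k_0}t$ for $t\ge e^{\sqrt n/2}$. On this range of times we subtract $c(t)\Delta e^{t\Delta}\delta_0$ from $\omega$ and rescale the initial time to $1$.

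We obtain an approximate solution on $[1,2T_0]$, with $T_0=\frac12e^{\sqrt n/2}$, which obeys the same bounds. Now both $\omega$ and $f$ are orthogonal to $1$ and to $|x|^2$. The velocity $W$ has size $\eps^{-2}t^{-1/2}$ on a set of area $\asymp t$ in each vortex core. Therefore
\begin{equation}\label{alive}
E(t):=\|W(t)\|_{L^2}^2\ge1\qquad(1\le t\le T_0).
\end{equation}

Cut $f$ off smoothly in time between $T_0$ and $2T_0$. From now on $\omega$ denotes the global solution of the planar Navier--Stokes equations with this force and the same value at $t=1$. It is unchanged for $t\le T_0$, and it keeps the symmetry and the two orthogonality conditions. We have $\|\omega\|_{L^1}\la1$. Nash's estimate \cite{Nash}, which is uniform over divergence-free drifts, gives $\|\omega\|_{L^\infty}\la t^{-1}$. Hence $|W|\la t^{-1/2}$, and parabolic regularity bounds the derivatives of $W$. By (b) and (a),
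\[
\omega\in\OO(t^{-1}),\qquad\psi:=\Delta^{-1}\omega\in\OO(1)\qquad\text{on }[1,\infty).
\]

Let $\mathcal I(t)=\int_1^tE$. For $t\ge2T_0$, Duhamel's formula and \eqref{alive} give $|\widehat W(t,\xi)|\lesssim|\xi|\,\mathcal I(t)$. By Fourier splitting \cite{Schonbek}, $E\lesssim\rho^4\mathcal I^2+\rho^{-2}\|\nabla W\|_{L^2}^2$ for every $\rho>0$. Hence
\[
\dot E\le-cE^{3/2}/\mathcal I\qquad(t\ge2T_0).
\]
Thus $2\sqrt E+c\log\mathcal I$ is nonincreasing, and
\[
T:=\tfrac12\mathcal I(\infty)\in[T_0/3,\infty).
\]
Inserting $\mathcal I\le2T$ in the same inequality gives $\sqrt E\la m:=\min\{1,T/t\}$.

Interpolation with $\psi\in\OO(1)$ now gives $\sqrt t\,W\in\OO(m^{9/10})$. By (a),
\[
(\partial_t-\Delta)\psi=\Delta^{-1}(f-W\cdot\nabla\omega)\in\OO(m^{9/5}/t),
\]
so (b) improves the bound to $\psi\in\OO(m)$.

We can now define the fields of Proposition~\ref{block}.
\begin{itemize}
\item Since $\int\psi=\frac14\int|x|^2\omega=0$, we have $\varphi=\Delta^{-1}\psi\in\OO(tm)$. Put $S=\nabla\nabla^\perp\varphi+(\nabla\nabla^\perp\varphi)^{\mathsf T}$. Then $S\in\OO(m)$, $\Div S=W$ and $\int S=0$.
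\item Put $P=-\Delta^{-1}\Div\Div(W\otimes W)\in\OO(m^2/t)$. Let $\mathfrak e\in\OO(\eps^{k_0}m/t)$ be the antisymmetric matrix with $\Div\mathfrak e=\nabla^\perp\Delta^{-1}f$. Then \eqref{B1} holds.
\item Let $(\partial_t-\Delta)\Pi=-P$ with $\Pi(1)=0$. Then $\Pi\in\OO(m)$ by (b). Testing the equation for $P$ with $|x|^2$ gives $\int P=-E/2$. Hence $\int\Pi=\mathcal I(t)/2$ and $|\int\Pi-T|\la T^2/t$.
\item Let $(\partial_t-\Delta+W\cdot\nabla)\Theta=(2-D)P$ with $\Theta(1)=D\Pi(1)$, and let $(\partial_t-\Delta)Y=-\Theta W$ with $Y(1)=0$. By (b), $\Theta\in\OO(m)$ and $Y\in\OO(\sqrt t\,m)$. By uniqueness for the heat equation, $\Theta=D\Pi+\Div Y$.
\item Write $\Theta W=\nabla\Delta^{-1}\Div(\Theta W)+\nabla^\perp\Delta^{-1}\operatorname{curl}(\Theta W)$. By (a), this has the form $\Div B$ with $B\in\OO(m)$.
\end{itemize}

Finally, we use the Navier--Stokes scaling to send the time $T$ to $1$. The fields are then defined for $t\ge1/T$, and \eqref{B1} and \eqref{B2} hold. Only finitely many of the bounds above are needed. So there is an absolute constant $C_0$ such that \eqref{B3} and \eqref{B4} hold with $\eps^{-C_0}$ in place of $A$ and $\eps^{-k_0}$ in place of $A^M$.

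Given $M$, take $k_0\ge2C_0M$. Given a large $A$, take the largest $n$ with $\eps^{-C_0}\le A$. Then $A\le\eps^{-2C_0}$, so $A^M\le\eps^{-k_0}$. Moreover $1/T\le6e^{-\sqrt n/2}\le\eps^{k_0}\le A^{-M}$. This completes the proof of Proposition~\ref{block}. \qed

\end{document}
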